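\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HSC}{\mathrm{HSC}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\ct}{\operatorname{ct}}

\title[Geodesic balls and holomorphic sectional curvature]{Geodesic balls, holomorphic sectional curvature and volume comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

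\begin{abstract}
We prove the sharp volume comparison theorem for geodesic balls, with rigidity, on complete K\"ahler manifolds whose holomorphic sectional curvature is bounded below by an arbitrary real constant. We also show that the relative volume comparison theorem holds up to a dimensional factor, and that in high dimensions this factor cannot be taken to be one.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound for the Ricci curvature of a complete Riemannian manifold controls the volume of its geodesic balls in two ways. By Bishop's theorem, no ball is larger than the ball of the same radius in the model space. By Gromov's refinement, the ratio of the two volumes is non-increasing in the radius. Both results come from a pointwise estimate for the Laplacian of the distance function.

In K\"ahler geometry the natural models are the complex space forms. Li and Wang \cite{LW05} compared balls with these models under a lower bound for the holomorphic bisectional curvature. Ni and Zheng \cite{NZ18} did so under lower bounds for both the holomorphic sectional curvature (HSC) and the orthogonal Ricci curvature, and Fan, Xiong and Yang \cite{FXY25} under positive lower bounds for both HSC and the Ricci curvature. In all these cases the Ricci curvature is bounded below.

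A lower bound for HSC alone gives no lower bound for the Ricci curvature. Tsukamoto \cite{Tsu57} showed that $\HSC\ge2$ implies $\operatorname{diam}M\le\pi/\sqrt2$. Liu \cite{Liu16} characterized $\HSC\ge0$ by a three circle theorem, and remarked that volume comparison was unknown under this condition. Xiong and Yang \cite[Theorem 1.1]{XY24} proved that $\HSC\geq 2$ implies
\begin{equation}\label{total}
\Vol(M,\om)\le\Vol(\CP^n,\om_{\mathrm{FS}}),
\end{equation}
with rigidity, provided that the conjugate radius at some point is at least $\pi/\sqrt2$. They asked whether volume comparison holds in general \cite[Problem 3.5]{XY24}. Recently Datar and Seshadri \cite{DS26}, presenting a proof found by ChatGPT, obtained \eqref{total} and its rigidity without the assumption on the conjugate radius. That proof counts sections of ample line bundles. It concerns the total volume of a compact manifold, and it needs a positive curvature bound.

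In this paper we compare the volume of every geodesic ball, for lower bounds of any sign, on compact and noncompact manifolds.

We first fix some notation. Manifolds are connected and have complex dimension $n\ge2$. For a unit vector $v$ we write $H(v)=R(Jv,v,v,Jv)$. Let $M_c$ be the simply connected complex space form with $\HSC\equiv2c$. Put $D_c=\pi/\sqrt{2c}$ if $c>0$ and $D_c=+\infty$ otherwise. Let $\sn_k$ solve $f''+kf=0$, $f(0)=0$, $f'(0)=1$, and let $\ct_k=\sn_k'/\sn_k$. A ball of radius $R\le D_c$ in $M_c$ has volume
\[
V_c(R)=\frac{(2\pi\rho(R))^n}{n!},\qquad\text{where}\quad \rho=\frac12\sn_{c/2}^2 .
\]
Our main result is the following.

\begin{thm}\label{main1}
Let $(M,\om)$ be a complete K\"ahler manifold, $p\in M$, $c\in\R$, and let $R\le D_c$ be a positive real number. If $\HSC\ge2c$ on $B(p,R)$, then
\begin{equation}\label{bishop}
\Vol B(p,R)\le V_c(R).
\end{equation}
Equality holds if and only if $B(p,R)$ is isometrically biholomorphic to a ball of radius $R$ in $M_c$.
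\end{thm}

\noindent The case $c=1$, $R=\pi/\sqrt2$ gives \eqref{total} and its rigidity, by a proof independent of \cite{DS26}. For the inequality \eqref{bishop} we use only the bound $H(\gamma')\ge2c$ along minimizing geodesics $\gamma$ from $p$. The same is true of the next theorem, which is the relative version.

\begin{thm}\label{main2}
Under the assumptions of Theorem \ref{main1}, for all $0<r<R$,
\[
\frac{\Vol B(p,R)}{V_c(R)}\le C_n\,\frac{\Vol B(p,r)}{V_c(r)},\qquad C_n=3(10n)^{2n}.
\]
\end{thm}

\noindent Several familiar consequences of a Ricci curvature bound therefore hold for HSC.

\begin{cor}\label{main3}
Let $(M,\om)$ be a complete K\"ahler manifold with $\HSC\ge2c$.
\begin{enumerate}
\item If $c=0$, then $\Vol B(p,R)\le\pi^nR^{2n}/n!$ and $\Vol B(p,2R)\le4^nC_n\Vol B(p,R)$ for all $p$ and $R$.
\item If $c<0$, then the volume entropy is at most $n\sqrt{2|c|}$, and the bottom of the spectrum of the Laplace--Beltrami operator is at most $n^2|c|/2$. Both bounds are attained by $M_c$.
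\item For fixed $n$ and $c$, the class of all such pointed manifolds is precompact in the pointed Gromov--Hausdorff topology.
\end{enumerate}
\end{cor}

\noindent The spectral bound in (2) was proved in \cite{LW05} under a bisectional curvature bound. It is natural to expect that Theorem \ref{main2} holds with $C_n=1$, which is the exact analog of Gromov's monotonicity. This is false.

\begin{thm}\label{main4}
For every sufficiently large $n$ there exist a K\"ahler metric on $\CP^n$ with $\HSC>0$, a point $p$, and radii $r_1<r_2$ such that
\[
\frac{\Vol B(p,r_1)}{r_1^{2n}}<\frac{\Vol B(p,r_2)}{r_2^{2n}}.
\]
Consequently, for such $n$ and every $c\in\R$, Theorem \ref{main2} fails with $1$ in place of $C_n$.
\end{thm}

\noindent We do not know whether monotonicity holds in low dimensions (Problem \ref{problem}).

Let us describe the proof of Theorem \ref{main1}. The curvature bound controls the complex Hessian of the distance function on one complex line, the radial one. This is the observation behind the three circle theorem \cite{Liu16}. It yields a function, negative exactly on $B(p,R)$, which no strictly $\om$-plurisubharmonic function can touch from below except near $p$. We use it as a barrier for a Monge--Amp\`ere equation, and thereby move the whole volume of $B(p,R)$ into a tiny ball around $p$, where it can be computed. The equation is of the type used by Berman \cite{Ber19} to approximate envelopes. The main difficulty is that the manifold is not compact and has no known pseudoconvexity or volume growth bound, so that mass could be lost at infinity. We overcome this by a conformal change of the metric far from $p$, similar to Hochard's device in Ricci flow \cite{Hoc16}.

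\section{Estimates of Monge--Amp\`ere mass}

In this section we prove a volume estimate that involves no curvature assumption. We write $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$, so that $dd^c=\sqrt{-1}\partial\bar\partial$ and $df\wedge d^cf\le\frac12|df|^2\om$. The volume form is $\om^n/n!$. For a Hermitian metric $\alpha$ we put $\alpha_u=\alpha+dd^cu$. We need the following existence theorem.

\begin{thm}[{Guan--Li \cite[Theorem 1.1]{GL10}}]\label{GL}
Let $(\overline\Omega,\alpha)$ be a compact Hermitian manifold with smooth nonempty boundary, and let $F\in C^\infty(\overline\Omega\times\R)$ be positive. Suppose that $w\in C^\infty(\overline\Omega)$ satisfies $\alpha_w>0$ and $\alpha_w^n\ge F(x,w)\alpha^n$. Then there is $u\in C^\infty(\overline\Omega)$ with $\alpha_u>0$, $\alpha_u^n=F(x,u)\alpha^n$, and $u=w$ on $\partial\Omega$.
\end{thm}

\noindent The next lemma is the place where completeness is essential.

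\begin{lemma}\label{mass}
Let $(M,\om)$ be a complete K\"ahler manifold and $E\subset M$ a compact set. Let $A,N,\eps>0$ and $\chi(t)=1-e^{Nt}$. There exist a relatively compact domain $\Omega\supset E$ and a Hermitian metric $\alpha$ on $\overline\Omega$, equal to $\om$ near $E$, with the following property. For all large $\beta$ and every smooth $\phi$ supported in $E$ with $-A\le\phi\le0$, there is $u\in C^\infty(\overline\Omega)$ such that
\begin{equation}\label{MA}
\alpha_u>0,\qquad\alpha_u^n=e^{\beta(u-\phi)}\alpha^n,\qquad -A\le u\le0,
\end{equation}
and
\begin{equation}\label{massineq}
\int_\Omega\chi(u)\,\alpha^n\le(1+\eps)\int_\Omega\chi(u)\,\alpha_u^n.
\end{equation}
\end{lemma}

\begin{proof}
If $M$ is compact, we take $\Omega=M$ and $\alpha=\om$, and solve the equation by the Aubin--Yau theorem \cite{Aub78,Yau78}. The estimates below then apply with $\sigma=0$.

Suppose that $M$ is noncompact, and let $\delta>0$. By completeness there is $\zeta\in C_c^\infty(M,[0,1])$ with $\zeta=1$ near $E$ and $|d\zeta|\le\delta$. Choose a smooth relatively compact domain $\Omega\supset\supp\zeta$. For $0<\eta<1$ set
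\[
\alpha=e^\sigma\om,\qquad\sigma=-2\log\bigl(\eta+(1-\eta)\zeta\bigr).
\]
Then, for every $\eta$,
\begin{equation}\label{torsion}
d\alpha=d\sigma\wedge\alpha,\qquad d\sigma\wedge d^c\sigma\le2\delta^2\alpha.
\end{equation}

Choose $w\in C^\infty(\overline\Omega)$ with $w<0$ in $\Omega$, $w=-A$ near $\supp\zeta$, and $w=0$, $\Delta w>0$ on $\partial\Omega$. Near the boundary one may take $w=-t+Bt^2$, where $t$ is the distance to $\partial\Omega$ and $B$ is large. On $\supp\zeta$ we have $\alpha_w=\alpha$ and $w\le\phi$. Elsewhere $\phi=0$, $\alpha=\eta^{-2}\om$, and
\[
\alpha_w^n/\alpha^n=1+\tfrac12\eta^2\Delta w+O(\eta^4).
\]
Fix $\eta$ so small that $\alpha_w>0$ and this ratio is at least $1$ near $\partial\Omega$ and at least $1/2$ everywhere. Then $\alpha_w^n\ge e^{\beta(w-\phi)}\alpha^n$ for all large $\beta$, independently of $\phi$. Theorem \ref{GL} gives a solution $u$ of the equation in \eqref{MA} with $u=0$ on $\partial\Omega$. At an interior maximum of $u$ one has $u\le\phi$, and at an interior minimum one has $u\ge\phi$. Hence $-A\le u\le0$.

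It remains to prove \eqref{massineq}. For $0\le j\le n-1$ put $T_j=\alpha_u^j\wedge\alpha^{n-1-j}$, and let $T=\sum_j T_j$. Since $d\alpha_u=d\alpha$, we have $dT_j=d\sigma\wedge S_j$, where
\[
0\le S_j=jT_{j-1}+(n-1-j)T_j\le nT.
\]
Define nonnegative numbers
\[
m_j=\int_\Omega\chi(u)\,\alpha_u^j\wedge\alpha^{n-j},\qquad
e_j=-\int_\Omega\chi'(u)\,du\wedge d^cu\wedge T_j,\qquad
X=\sum_{j=0}^{n-1}(m_j+e_j).
\]
As $\chi(u)=0$ on $\partial\Omega$, Stokes' theorem gives
\[
m_{j+1}-m_j=\int_\Omega\chi(u)\,dd^cu\wedge T_j=e_j+\int_\Omega\chi(u)\,d^cu\wedge d\sigma\wedge S_j.
\]
On $[-A,0]$ we have $\chi\le N^{-1}e^{NA}|\chi'|$. By the Cauchy--Schwarz inequality and \eqref{torsion}, the last integral is bounded in absolute value by
\[
n\Bigl(\int_\Omega\chi(u)\,du\wedge d^cu\wedge T\Bigr)^{1/2}\Bigl(2\delta^2\int_\Omega\chi(u)\,\alpha\wedge T\Bigr)^{1/2}\le C\delta X,
\]
where $C$ depends only on $n$, $N$ and $A$. Summing from $j$ to $n-1$, we get
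\[
m_j+e_j\le m_n+nC\delta X\qquad(0\le j\le n-1).
\]
If $\delta$ is small, this implies first $X\le2nm_n$ and then $m_0\le(1+2n^2C\delta)m_n$. So \eqref{massineq} holds if $\delta$ is chosen small enough at the start.
\end{proof}

We say that a smooth function $u$ \emph{touches} a continuous function $\psi$ at $x$ if $u-\psi$ has a local maximum at $x$. We call $\psi$ a \emph{supersolution} at $x$ if no smooth $u$ with $\om_u(x)>0$ touches it there. If $\psi=\min(\psi_1,\psi_2)$ and $\psi(x)=\psi_1(x)$, then any function touching $\psi$ at $x$ also touches $\psi_1$ at $x$. Thus a minimum of supersolutions is a supersolution.

\begin{prop}\label{key}
Let $(M,\om)$ be a complete K\"ahler manifold, $\psi\le0$ a continuous function with compact support, $K\subset\{\psi<0\}$ a nonempty compact set, and $\Lambda\ge1$. Assume that
\begin{enumerate}
\item[(i)] $\psi$ is a supersolution at every point of $\{\psi<0\}\setminus K$;
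\item[(ii)] $\om_u\le\Lambda\om$ at $x$ whenever $u$ touches $\psi$ at a point $x\in K$.
\end{enumerate}
Then
\begin{equation}\label{keya}
\Vol\{\psi<0\}\le\Lambda^n\Vol(K).
\end{equation}
Moreover, if $s>0$ and $U=\{x:d(x,K)<s\}$, then
\begin{equation}\label{keyb}
\Vol\{\psi<0\}\le3\Bigl(1+\frac{2n^2}{s^2}\bigl(\sup_U\psi-\min_M\psi\bigr)\Bigr)^n\Vol(U).
\end{equation}
\end{prop}

\begin{proof}
Let $U_0\subset U$ be an open neighborhood of $K$. Apply Lemma \ref{mass} with $E=\overline U\cup\supp\psi$ and $A=-\min\psi$. Multiplying $\psi$ by a cutoff function and smoothing, we find smooth functions $\phi_\beta$ supported in $U_0$ with
\[
-A\le\phi_\beta\le0,\qquad\phi_\beta\ge\psi-\beta^{-2}\ \text{ on }M,\qquad\phi_\beta\le\psi+\beta^{-2}\ \text{ on }K.
\]
Let $u=u_\beta$ be the corresponding solution of \eqref{MA}. We claim that
\begin{equation}\label{below}
u\le\psi+\beta^{-1}n\log\Lambda+\beta^{-2}\quad\text{on }\overline\Omega.
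\end{equation}
Let $x$ be a maximum point of $u-\psi$. If $\psi(x)=0$, the maximum is nonpositive. Otherwise $x\in E$, so $\alpha=\om$ near $x$ and $u$ touches $\psi$ at $x$. Then $x\in K$ by (i), and $e^{\beta(u-\phi_\beta)}(x)\le\Lambda^n$ by (ii). This proves \eqref{below}. It follows that
\begin{equation}\label{density}
\om_u^n\le e^{2/\beta}\Lambda^n\om^n\quad\text{on }U_0.
\end{equation}

Outside $U_0$ we have $\chi(u)\alpha_u^n\le N|u|e^{\beta u}\alpha^n\le N\beta^{-1}\alpha^n$, and $\Omega$ and $\alpha$ do not depend on $\beta$. Since $\chi$ is decreasing and $0\le\chi(u)\le1$, \eqref{massineq} and \eqref{below} give
\begin{equation}\label{concentrate}
\int_{\{\psi<0\}}(1-e^{N\psi})\,\om^n\le(1+\eps)\limsup_{\beta\to\infty}\int_{U_0}\om_{u_\beta}^n.
\end{equation}
Insert \eqref{density}, let $\eps\to0$ and $N\to\infty$, and shrink $U_0$ to $K$. This gives \eqref{keya}.

For \eqref{keyb} we use a form of the Chern--Levine--Nirenberg inequality that needs only a gradient bound for the cutoff function. Take $U_0=\{d(\cdot,K)<s/3\}$. Choose $\zeta\in C_c^\infty(U,[0,1])$ with $\zeta=1$ on $U_0$ and $|d\zeta|\le2/s$. Fix $B>\sup_U\psi+A$. For large $\beta$, \eqref{below} shows that $f=e^{(u+A)/B}$ takes values in $[1,3]$ on $U$. For $1\le k\le n$, the form $T=\om_u^{k-1}\wedge\om^{n-k}$ is closed and positive on $U$. Hence
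\begin{align*}
\int_U\zeta^{2k}f\,dd^cu\wedge T
&=-\frac1B\int_U\zeta^{2k}f\,du\wedge d^cu\wedge T-2k\int_U\zeta^{2k-1}f\,d\zeta\wedge d^cu\wedge T\\
&\le k^2B\int_U\zeta^{2k-2}f\,d\zeta\wedge d^c\zeta\wedge T
\le\frac{2n^2B}{s^2}\int_U\zeta^{2k-2}f\,\om\wedge T.
\end{align*}
So $I_k=\int_U\zeta^{2k}f\,\om_u^k\wedge\om^{n-k}$ satisfies $I_k\le(1+2n^2B/s^2)I_{k-1}$. Therefore
\[
\int_{U_0}\om_u^n\le I_n\le3\bigl(1+2n^2B/s^2\bigr)^n\int_U\om^n.
\]
Insert this in \eqref{concentrate} and let $\eps\to0$, $N\to\infty$ and $B\downarrow\sup_U\psi+A$.
\end{proof}

\section{Volume comparison and rigidity theorems for geodesic balls}

In this section we prove Theorem \ref{main1}, Theorem \ref{main2} and Corollary \ref{main3}. Let $d_p=d(p,\cdot)$. For a unit vector $v$ put
\[
\Delta_vf=\nabla^2f(v,v)+\nabla^2f(Jv,Jv),\qquad\text{so that}\qquad\om_f(v,Jv)=1+\tfrac12\Delta_vf.
\]
Let $\gamma:[0,l]\to M$ be a unit speed minimizing geodesic from $p$ to $x$, with $l<D_c$, and let $v=\gamma'(l)$. For $0<\eta<l$, Calabi's barrier $d_\eta=\eta+d(\gamma(\eta),\cdot)$ is smooth near $x$. It satisfies $d_\eta\ge d_p$ and $|\nabla d_\eta|=1$ there, and $d_\eta(x)=l$, $\nabla d_\eta(x)=v$. The index lemma, applied to the field $\sn_{2c}(t-\eta)J\gamma'(t)$, gives
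\begin{equation}\label{radial}
\limsup_{\eta\to0}\Delta_vd_\eta(x)\le\ct_{2c}(l)-\int_0^l\bigl(H(\gamma')-2c\bigr)\frac{\sn_{2c}^2(t)}{\sn_{2c}^2(l)}\,dt.
\end{equation}

Note that $\rho'=\sn_{2c}$ and $(\rho')^2=2\rho(1-c\rho)$. For $0<R<D_c$ define
\[
F_R(t)=-\int_t^R\frac{2(\rho(R)-\rho(y))}{\rho'(y)}\,dy\quad(0<t\le R),\qquad F_R(t)=0\quad(t\ge R).
\]
On $(0,R)$ we have $F_R<0$, $F_R'>0$ and
\begin{equation}\label{ODE}
F_R''+\ct_{2c}F_R'=-2.
\end{equation}
Regarded as a function of $\rho$, $F_R$ has derivative $(\rho(R)-\rho)/(\rho(1-c\rho))$. This is decreasing because $c\rho(R)<1$. For $0<a<R$ we replace $F_R$ on $[0,a]$ by its tangent line in the variable $\rho$:
\[
\psi_{a,R}=\begin{cases}F_R(d_p),&d_p\ge a,\\ F_R(a)+\kappa\bigl(\rho(d_p)-\rho(a)\bigr),&d_p\le a,\end{cases}
\qquad\kappa=\frac{\rho(R)-\rho(a)}{\rho(a)(1-c\rho(a))}.
\]
Then $\{\psi_{a,R}<0\}=B(p,R)$. By concavity,
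\begin{equation}\label{tangent}
\psi_{a,R}\le\min\psi_{a,R}+\kappa\rho(d_p)\quad\text{on }B(p,R),
\end{equation}
with equality on $\overline B(p,a)$.

\begin{lemma}\label{barrier}
If $\HSC\ge2c$ on $B(p,R)$, then $\psi_{a,R}$ satisfies the assumptions of Proposition \ref{key} with $K=\overline B(p,a)$ and some $\Lambda$. As $a\to0$, one can choose $\Lambda$ so that $\Lambda^n\Vol(K)\to V_c(R)$.
\end{lemma}

\begin{proof}
Suppose that $u$ touches $\psi_{a,R}$ at $x$. If $a<d_p(x)<R$, then $u$ also touches $F_R(d_\eta)$ at $x$. Thus
\[
2\om_u(v,Jv)\le2+F_R''+F_R'\,\Delta_vd_\eta.
\]
Letting $\eta\to0$ and using \eqref{radial} and \eqref{ODE}, we get $\om_u(v,Jv)\le0$. This proves (i).

If $x\in K$, then $u$ touches $\kappa\rho(d_p)$ at $x$ by \eqref{tangent}. The sectional curvature is bounded on the compact set $K$. By the Hessian comparison theorem, the Hessian of $\rho(d_p)$ is therefore bounded above on $K$ in the barrier sense. This proves (ii).

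Finally, $\rho(d_p)$ is smooth near $p$, and $dd^c\rho(d_p)=\om$ at $p$. As $a\to0$ we may thus take
\[
\Lambda=1+(1+o(1))\kappa=(1+o(1))\rho(R)/\rho(a),
\]
while $\Vol(K)=(1+o(1))(2\pi\rho(a))^n/n!$.
\end{proof}

For the equality case we show that the barrier can be pushed outward at the end of any geodesic along which the curvature bound is somewhere strict.

\begin{lemma}\label{push}
Let $R<D_c$ and $\HSC\ge2c$ on $B(p,R)$. Let $Y\subset\{d_p=R\}$ be a compact set. Suppose that each point of $Y$ is joined to $p$ by a minimizing geodesic along which $H(\gamma')\not\equiv2c$. Then $Y$ has a neighborhood $W_Y$ such that, for all $R'<R$ sufficiently close to $R$,
\[
\Vol\bigl(B(p,R')\cup W_Y\bigr)\le V_c(R').
\]
\end{lemma}

\begin{proof}
Fix $x\in Y$. By \eqref{radial} there are $\eta,\lambda>0$ and a small neighborhood $W$ of $x$, disjoint from $\overline B(p,R/2)$, on which $d_\eta$ is smooth, $d_\eta<D_c$, and
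\[
\Delta_vd_\eta\le\ct_{2c}(d_\eta)-\lambda,\qquad v=\nabla d_\eta.
\]
Choose $f_1,f_2\in C_c^\infty(W,[0,1])$ with $f_1(x)=1$ and $f_2=1$ on $\supp f_1$. For small $\delta_1,\delta_2>0$ and $R'\in[3R/4,R)$, set
\[
w=d_\eta-\delta_1f_1,\qquad\varphi=(1+\delta_2f_2)F_{R'}(w).
\]
We work on $\{\varphi<0\}=\{w<R'\}$, and $C$ denotes constants independent of $R'$, $\delta_1$ and $\delta_2$. By \eqref{ODE},
\[
\Delta_v\bigl(F_{R'}(w)\bigr)\le-2-\lambda F_{R'}'(w)+C\delta_1\mathbf 1_{\supp f_1}.
\]
Since $F_{R'}'(w)$ is comparable to $R'-w$, we have $|F_{R'}(w)|\le CF_{R'}'(w)$. Hence
\[
\Delta_v\varphi\le-2-2\delta_2f_2-(\lambda-C\delta_2)F_{R'}'(w)+C\delta_1\mathbf 1_{\supp f_1}.
\]
Fix $\delta_2$ with $C\delta_2\le\lambda$, and then $\delta_1$ with $C\delta_1\le2\delta_2$. We obtain $\Delta_v\varphi\le-2$, so $\varphi$ is a supersolution wherever it is negative.

If $R'>R-\delta_1/2$, then $\varphi<0$ on the fixed neighborhood $W'=\{w<R-\delta_1/2\}$ of $x$. Outside $\supp f_2$ we have $\varphi=F_{R'}(d_\eta)\ge\psi_{a,R'}$ for all $a<R/2$.

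Cover $Y$ by finitely many such sets $W_1',\dots,W_m'$, and let $W_Y$ be their union. Put $\psi=\min(\psi_{a,R'},\varphi_1,\dots,\varphi_m)$, where $\varphi_i$ is omitted outside its domain. Then $\psi$ is continuous, has compact support, and equals $\psi_{a,R'}$ near $K=\overline B(p,a)$. It is negative on $B(p,R')\cup W_Y$ and is a supersolution on $\{\psi<0\}\setminus K$. Apply \eqref{keya} and Lemma \ref{barrier}, and let $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $R<D_c$, the inequality \eqref{bishop} follows from \eqref{keya} and Lemma \ref{barrier} by letting $a\to0$. The case $R=D_c$ follows by taking a limit.

Suppose that equality holds in \eqref{bishop}. Let $\mathbb S$ be the unit sphere of $T_pM$. For $\theta\in\mathbb S$ let $\gamma_\theta(t)=\exp_p(t\theta)$, let $\ell(\theta)$ be its cut time, and let $j(t,\theta)$ be the Jacobian determinant of $\exp_p$ in polar coordinates. The model Jacobian is $j_c=\sn_{2c}\sn_{c/2}^{2n-2}$. Consider the compact set
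\[
Z=\{\theta\in\mathbb S:\ \ell(\theta)\ge R\ \text{ and }\ H(\gamma_\theta')\equiv2c\text{ on }[0,R]\}.
\]

\emph{Step 1: $0\le j(t,\theta)\le j_c(t)$ for $\theta\in Z$ and $t\le R$.} Here we follow \cite[Section 3]{XY24}. Along $\gamma=\gamma_\theta$, the vector $\gamma'$ minimizes the holomorphic sectional curvature. By \cite[Lemma 6.1]{Yan18}, a minimizing unit vector $v$ satisfies
\[
R(E,v,v,E)+R(JE,v,v,JE)\ge\tfrac12H(v)
\]
for every unit vector $E\perp v,Jv$. Let $E_1,\dots,E_{2n-2}$ be a parallel unitary frame of $\{\gamma',J\gamma'\}^\perp$, consisting of pairs $E,JE$. The index lemma, applied to the fields
\begin{equation}\label{fields}
\sn_{2c}(t)J\gamma'(t),\qquad\sn_{c/2}(t)E_i(t),
\end{equation}
gives $\partial_t\log j\le\ct_{2c}+(2n-2)\ct_{c/2}=\partial_t\log j_c$ on $(0,R)$. This proves Step 1. It also shows that the fields \eqref{fields} are Jacobi fields if $j\equiv j_c$.

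\emph{Step 2: $Z=\mathbb S$.} Let $\mathcal U\subset\mathbb S$ be any open set containing $Z$. We claim that for $R'<R$ close to $R$,
\begin{equation}\label{shell}
|\mathbb S|\int_{R'}^Rj_c\,dt=V_c(R)-V_c(R')\le\int_{\mathcal U}\int_{R'}^R\mathbf 1_{\{t<\ell(\theta)\}}\,j(t,\theta)\,dt\,d\theta.
\end{equation}

Assume first that $R<D_c$. Apply Lemma \ref{push} to
\[
Y=\{\gamma_\theta(R):\theta\notin\mathcal U,\ \ell(\theta)\ge R\}.
\]
By compactness and the continuity of $\ell$, if $R'$ is close to $R$, then $\gamma_\theta(t)\in W_Y$ whenever $\theta\notin\mathcal U$ and $R'\le t<\min(R,\ell(\theta))$. So the right side of \eqref{shell} is at least the volume of $B(p,R)\setminus(B(p,R')\cup W_Y)$, and \eqref{shell} follows. Divide \eqref{shell} by $R-R'$, let $R'\to R$, and shrink $\mathcal U$ to $Z$. By Step 1,
\[
|\mathbb S|\,j_c(R)\le\int_Z|j(R,\theta)|\,d\theta\le|Z|\,j_c(R).
\]

Assume next that $R=D_c$. The index form of $\sn_{2c}(t)J\gamma_\theta'$ on $[0,R]$ equals $-\int_0^R(H(\gamma_\theta')-2c)\sn_{2c}^2\,dt$. Hence each $\gamma_\theta$ has a conjugate point in $(0,R]$, and $\ell(\theta)=R$ only if $\theta\in Z$. Thus $\ell\le R'$ outside $\mathcal U$ when $R'$ is close to $R$, and \eqref{shell} follows from \eqref{bishop} for the radius $R'$. Since $j(\cdot,\theta)$ has a zero in $[\ell(\theta),R]$, we have
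\[
j(t,\theta)\le(R-t)\max_{[R',R]}|\partial_tj(\cdot,\theta)|\qquad\text{for }R'\le t<\ell(\theta).
\]
Divide \eqref{shell} by $(R-R')^2/2$ and pass to the limit as before. Using Step 1, $j_c(R)=0$ and $j_c'(R)\ne0$, we get
\[
0<|\mathbb S|\,|j_c'(R)|\le\int_Z|\partial_tj(R,\theta)|\,d\theta\le|Z|\,|j_c'(R)|.
\]
In both cases the closed set $Z$ has full measure, so $Z=\mathbb S$.

\emph{Step 3.} Now $\exp_p:B(0,R)\to B(p,R)$ is a diffeomorphism and $j\le j_c$. Equality of the volumes forces $j\equiv j_c$, so the fields \eqref{fields} are Jacobi fields along every $\gamma_\theta$. These fields determine $d\exp_p$ in terms of parallel transport, which preserves both the metric and $J$. Hence the pullbacks of the metric and of $J$ to $B(0,R)$ coincide with those of $M_c$. So $B(p,R)$ is isometrically biholomorphic to the model ball. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
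We may assume that $R<D_c$. Let $c_-=\max(-c,0)$, $s=\min(r/2,c_-^{-1/2})$ and $a=r-s$, where $s=r/2$ if $c\ge0$. Then
\[
\kappa\le\frac{\rho(R)}{\rho(a)(1+c_-\rho(a))},\qquad\rho(r)\le7\rho(a),\qquad\rho(a)\le s^2(1+c_-\rho(a)).
\]
The first inequality uses $c\rho(R)<1$. The second follows from the addition formula for $\sn_{c/2}$, since $s\le a$ and $\sn'_{c/2}(s)\le\cosh(1/\sqrt2)$. The third holds because either $s^2c_-=1$, or $a=s$ and $\rho(s)\le s^2$.

Apply \eqref{keyb} to $\psi=\psi_{a,R}$, with $K=\overline B(p,a)$ and $U=B(p,r)$. By \eqref{tangent},
\[
\frac{\sup_U\psi-\min\psi}{s^2}\le\frac{\kappa\rho(r)}{s^2}\le\frac{\rho(R)\rho(r)}{\rho(a)^2}\le49\,\frac{\rho(R)}{\rho(r)}.
\]
Since $\rho(R)\geq\rho(r)$, we obtain
\[
\Vol B(p,R)\le3(99n^2)^n\Bigl(\frac{\rho(R)}{\rho(r)}\Bigr)^n\Vol B(p,r)\le C_n\frac{V_c(R)}{V_c(r)}\Vol B(p,r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
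Part (1) is the case $c=0$ of Theorems \ref{main1} and \ref{main2}. If $c<0$, then $V_c(R)=O(e^{n\sqrt{2|c|}R})$, which gives the entropy bound. For $2b>n\sqrt{2|c|}$, the function $e^{-bd_p}$ therefore lies in $W^{1,2}(M)$, and its Rayleigh quotient is $b^2$. This gives the spectral bound. For (3) we may assume that $c\le0$. Theorem \ref{main2} then bounds the number of disjoint $r$-balls in an $R$-ball in terms of $n,c,r,R$, and Gromov's precompactness criterion applies.
\end{proof}

\section{Failure of monotonicity for the volume ratio}

In this section we prove Theorem \ref{main4} by constructing a toric metric. A related construction is due to S.~Zhang \cite{Zha26}, who obtained toric metrics with $\HSC>0$ by K\"ahler reduction.

Fix a small $h>0$, write $\tau=x_1+\dots+x_n$, and let
\[
P=\{x\in\R_{\ge0}^n:\tau\le1-h\},\qquad u_0=\sum_ix_i\log x_i+(1-h-\tau)\log(1-h-\tau).
\]
We recall the description of toric metrics due to Guillemin and Abreu \cite{Gui94,Abr03}. If $f$ is smooth and convex on $P$ and $u=u_0+f$, then
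\[
g=\tfrac12\sum u_{ij}\,dx_i\,dx_j+2\sum u^{ij}\,d\theta_i\,d\theta_j
\]
extends to a smooth K\"ahler metric on $\CP^n$ with moment map $x$. For $f=0$ it is a multiple of the Fubini--Study metric. The volume measure pushes forward to $(2\pi)^n$ times Lebesgue measure on $P$. Let $p$ be the fixed point over $0$. The distance from $p$ to a point over $x$ equals the distance from $0$ to $x$ in $(P,\frac12D^2u)$.

For $v\in\C^n$ and $\eta\in\R^n$, with subscripts denoting directional derivatives, put
\[
Q_f(v,\eta)=f_{vv\bar v\bar v}-4f_{\eta v\bar v}+2f_{\eta\eta}.
\]

\begin{lemma}\label{toric}
If $f\in C^\infty(P)$ and $Q_f\ge0$, then $f$ is convex and the metric defined by $u_0+f$ has $\HSC>0$.
\end{lemma}

\begin{proof}
Convexity is the case $v=0$. Let $\Phi$ be the Legendre transform of $u=u_0+f$. In holomorphic coordinates $w$ on the open orbit, $\om=dd^c\Phi(w+\bar w)$. Hence
\[
R(\xi,\bar\xi,\xi,\bar\xi)=-\Phi_{\xi\xi\bar\xi\bar\xi}+\Phi^{ab}\Phi_{a\xi\xi}\Phi_{b\bar\xi\bar\xi}.
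\]
Put $v=(D^2\Phi)\xi$. Differentiating $D^2\Phi=(D^2u)^{-1}$, we find
\begin{gather*}
\Phi^{ab}\Phi_{a\xi\xi}\Phi_{b\bar\xi\bar\xi}=u^{ab}u_{avv}u_{b\bar v\bar v},\\
\Phi_{\xi\xi\bar\xi\bar\xi}=-u_{vv\bar v\bar v}+u^{ab}\bigl(u_{avv}u_{b\bar v\bar v}+2u_{av\bar v}u_{bv\bar v}\bigr).
\end{gather*}
Therefore
\[
R(\xi,\bar\xi,\xi,\bar\xi)=u_{vv\bar v\bar v}-2u^{ab}u_{av\bar v}u_{bv\bar v}=\min_\eta Q_u(v,\eta),\qquad|\xi|^2=u_{v\bar v}.
\]
Since $Q_u=Q_{u_0}+Q_f\ge Q_{u_0}$ and $D^2u\le CD^2u_0$, the holomorphic sectional curvature is at least $C^{-2}$ times that of the metric defined by $u_0$.
\end{proof}

Fix $1\le k<n$ and a small absolute constant $a_0>0$. Define
\[
y=x_1+\dots+x_k,\quad t=1-\tau,\quad s=-\log t,\quad z=y/t,\quad a=a_0h^2t^{-2}e^{-z},
\]
and
\[
W=t\bigl(\tfrac12z^2+a\bigr).
\]
These are smooth functions of $(\tau,y)$ on the triangle $0\le y\le\tau\le1-h$, and $0<a\le a_0$ there. Below, $C_h$ denotes constants that depend on $h$ but not on $n$ or $k$.

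\begin{lemma}\label{W}
If $a_0$ is small enough, then
\begin{equation}\label{hessW}
t\bigl(\tfrac12dz^2+a\,ds^2\bigr)\le D^2W\le t\bigl(2\,dz^2+4a\,ds^2\bigr)
\end{equation}
and
\begin{equation}\label{QW}
Q_W(v,\eta)\ge-C_h\max\bigl(d\tau(\eta),0\bigr)^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix a point, at which $t$, $z$, $a$ take the values $t_*$, $z_*$, $a_*$. Introduce affine coordinates $(\sigma,\xi)$ centered there by $t=t_*(1-\sigma)$ and $y-z_*t=t_*\xi$. Up to an affine function, $W=t_*(W_0+a_*W_1)$, where
\[
W_0=\frac{\xi^2}{2(1-\sigma)},\qquad W_1=\frac{1}{1-\sigma}\exp\Bigl(-\frac{\xi}{1-\sigma}\Bigr).
\]
At the origin we have $d\sigma=ds$, $d\xi=dz$ and $\partial_\sigma^i\partial_\xi^jW_1=(-1)^j(i+j)!/j!$. Thus
\[
D^2W=t\bigl[dz^2+a(2\,ds^2-4\,ds\,dz+dz^2)\bigr],
\]
which gives \eqref{hessW} if $a_0\le1/8$.

Write the components of $v$ and $\eta$ in these coordinates, and put
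\[
A=|v^\sigma|^2,\quad B=\operatorname{Re}\bigl(v^\sigma\overline{v^\xi}\bigr),\quad E=|v^\xi|^2,\quad G=-\eta^\sigma,\quad Y=\eta^\xi.
\]
Then $\partial_v\partial_{\bar v}=A\partial_\sigma^2+2B\partial_\sigma\partial_\xi+E\partial_\xi^2$ and $B^2\le AE$. With $X=A+G$ and $Y'=Y-2B$, we have at the origin
\begin{align*}
Q_{W_0}&=4XE+2Y'^2,\\
Q_{W_1}&=24A^2-96AB+24AE+48B^2-16BE+E^2+4G(6A-12B+3E)\\
&\qquad+4Y(6A-6B+E)+4G^2+8GY+2Y^2.
\end{align*}
Suppose that $G\ge0$. Then $B^2\le XE$. With absolute constants $C$ and $C_0$,
\begin{align*}
Q_{W_1}&\ge X^2+E^2-C(X+E)(|B|+|Y'|)-C(B^2+Y'^2)\\
&\ge\tfrac12(X^2+E^2)-C_0(XE+Y'^2).
\end{align*}
If $a_0\le1/C_0$, it follows that
\[
Q_{W_0}+a_*Q_{W_1}\ge\tfrac12a_*(X^2+E^2+Y'^2).
\]
Suppose that $G<0$. Then $Q_{W_0}+a_*Q_{W_1}$ differs from its value at $G=0$ by at most $C|G|(A+E+|Y'|+|G|)$. By the previous estimate it is therefore at least $-CG^2/a_*$. Since $d\tau(\eta)=-t_*G$, and $t$ and $a$ have positive lower bounds depending only on $h$, this proves \eqref{QW}.
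\end{proof}

For large $N$, put $\delta=N^{-4}\le h$ and
\[
u=u_0+f,\qquad f=N^2(\tau+\delta)\log(\tau+\delta)+NW.
\]
For the function $(\tau+\delta)\log(\tau+\delta)$, the form $Q$ equals
\[
\frac2{\tau+\delta}\Bigl(d\tau(\eta)+\frac{|d\tau(v)|^2}{\tau+\delta}\Bigr)^2\ge\max\bigl(d\tau(\eta),0\bigr)^2.
\]
By \eqref{QW} and Lemma \ref{toric}, $u$ defines a metric with $\HSC>0$ when $N$ is large. Let $d_N$ be the distance from $0$ in $P$ for the metric
\[
g_N=N^{-2}D^2u=\frac{d\tau^2}{\tau+\delta}+\frac1ND^2W+\frac1{N^2}D^2u_0.
\]

\begin{lemma}\label{distance}
As $N\to\infty$, the following estimates hold uniformly in the interior of $P$:
\begin{enumerate}
\item $d_N\ge2\sqrt\tau+\tau^2a/(8N)-O(N^{-2})$;
\item $d_N\le2\sqrt\tau+C_h/N+O(N^{-2})$, if $t\ge3h/2$;
\item $d_N\le2\sqrt\tau+(z^2/s+2a)/N+O(N^{-2})$, if $t\ge3h/2$ and $z\le s/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi=2\sqrt{\tau+\delta}+\tau^2a/(8N)$. We have $d\tau=t\,ds$ and $d(\tau^2a)=a(2\tau\,ds-\tau^2dz)$. By \eqref{hessW},
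\[
g_N\ge\frac{t^2}{\tau+\delta}\Bigl(1+\frac{a(\tau+\delta)}{Nt}\Bigr)ds^2+\frac t{2N}dz^2.
\]
Since $\tau+\delta\le1$, this gives
\[
|d\Psi|_{g_N}^2\le1+\frac a{Nt}\Bigl(\frac{\tau\sqrt{\tau+\delta}}2-(\tau+\delta)+\frac{a\tau^4}{32}\Bigr)+O(N^{-2})\le1+O(N^{-2}).
\]
Part (1) follows, because $\Psi(0)=2N^{-2}$.

Consider now a path from $0$, parametrized by $\tau$, along which $D^2u_0(\dot x,\dot x)\le C_h/\tau$. Its length is at most
\[
2\sqrt{\tau_*}+\frac1{2N}\int_0^{\tau_*}D^2W(\dot x,\dot x)\,d\tau+O(N^{-2}),
\]
where a star denotes the value at the endpoint. The straight segment gives (2).

For (3), let $m=z_*/s_*\le1/2$ and use the path $z=ms$. We lift it to $P$ by keeping fixed the ratios among $x_1,\dots,x_k$ and those among $x_{k+1},\dots,x_n$. Along it $y=mse^{-s}\le\tau/2$ and $\dot y=m(1-s)$, so
\[
D^2u_0(\dot x,\dot x)=\frac{\dot y^2}y+\frac{(1-\dot y)^2}{\tau-y}+\frac1{t-h}\le\frac{C_h}\tau.
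\]
Also $a=a_0h^2e^{(2-m)s}$ along the path. By \eqref{hessW},
\[
\frac12\int_0^{\tau_*}D^2W(\dot x,\dot x)\,d\tau\le\int_0^{s_*}(m^2+2a)\,ds\le\frac{z_*^2}{s_*}+2a_*.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
We choose in turn a large number $L$, then $h$, then $n$ and $k$, and finally $N$. Put
\[
S=\frac{a_0}{100L^2},\qquad\tau_1=1-2Lh,\qquad\tau_2=1-2h,\qquad I=[Lh,2Lh],\qquad q=\frac y\tau.
\]
Choose $L>1$ so large that $a_0e^{-L/3}<S/4$. Then choose $h$ so small that $\tau_1>0.99$, $|\log2h|>2L$ and $L^2/|\log2h|<S/8$.

If $q\in I$ and $\tau=\tau_1$, then $z\le1$ and $a\ge a_0/(4eL^2)$. Hence
\[
\tau^2a/8>S.
\]
If $q\in I$ and $\tau=\tau_2$, then $L/3<z<L$ and $a\le a_0e^{-L/3}/4$. Hence
\[
z<s/2\qquad\text{and}\qquad z^2/s+2a<S/4.
\]
These strict inequalities persist for $\tau$ near $\tau_1$ and $\tau_2$ respectively.

Let $B_i=\{d_N<2\sqrt{\tau_i}\}$. By Lemma \ref{distance}, for large $N$ and up to null sets,
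\begin{align*}
B_1&\subset\Bigl\{\sqrt\tau\le\sqrt{\tau_1}-\frac{S}{2N}\mathbf 1_I(q)+O(N^{-2})\Bigr\},\\
B_2&\supset\Bigl\{\sqrt\tau\le\sqrt{\tau_2}-\frac1{2N}\Bigl(\frac S4+C_h\mathbf 1_{I^c}(q)\Bigr)-O(N^{-2})\Bigr\}.
\end{align*}
Under $(\tau,q)$, Lebesgue measure pushes forward to $\frac1{n!}d(\tau^n)\,d\mu(q)$. Here $\mu$ is the probability measure on $[0,1]$ with density proportional to $q^{k-1}(1-q)^{n-k-1}$. Therefore
\begin{align*}
\frac{n!\,|B_1|}{\tau_1^n}&\le1-\frac{n}{N\sqrt{\tau_1}}S\mu(I)+O(N^{-2}),\\
\frac{n!\,|B_2|}{\tau_2^n}&\ge1-\frac n{N\sqrt{\tau_2}}\Bigl(\frac S4+C_h\mu(I^c)\Bigr)-O(N^{-2}).
\end{align*}
Take $k=\lfloor3Lhn/2\rfloor$. The measure $\mu$ has mean $k/n$ and variance at most $1/n$, so $\mu(I)\to1$ as $n\to\infty$. As $S$ and $C_h$ do not depend on $n$, we have $S\mu(I)>S/4+C_h\mu(I^c)$ for all large $n$. For such $n$ and large $N$, it follows that $|B_1|/\tau_1^n<|B_2|/\tau_2^n$. The set $B_i$ is the moment image of the geodesic ball $B(p,r_i)$ with $r_i=N\sqrt{2\tau_i}$. This proves the first assertion.

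Finally, let $c\in\R$ and multiply the metric by $\lambda^2$. For small $\lambda$ the new metric has $\HSC\ge2c$. Since $V_c(\lambda r_i)/V_0(\lambda r_i)\to1$ as $\lambda\to0$, the ratio $\Vol B(p,r)/V_c(r)$ is then strictly larger at $r=\lambda r_2$ than at $r=\lambda r_1$.
\end{proof}

\noindent The construction uses the concentration of $\mu$, and so it needs a large dimension. This leaves the following question.

\begin{problem}\label{problem}
What is the best constant in Theorem \ref{main2}? Is it equal to $1$ for K\"ahler surfaces?
\end{problem}

\end{document}
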